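# Quasi-isometric rigidity and automorphisms of cactus groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge6$ we determine all quasi-isometries of the cactus group $J_n$. Each is uniformly close to an earthquake along a canonical family of hypersurfaces in the universal cover of $\overline{\mathcal M}_{0,n+1}(\mathbb R)$. We deduce that every finitely generated group quasi-isometric to $J_n$ is commensurable with it, that $\mathrm{Out}(J_n)=1$, and that $\mathrm{Out}(PJ_n)\cong S_{n+1}$. We also show that $J_n$ is quasi-isometric to a Coxeter group if and only if $n\le6$.

## 1. Introduction

The cactus group $J_n$ is generated by involutions $s_{p,q}$, $1\le p<q\le n$. Generators with disjoint intervals commute, and $s_{p,q}s_{m,r}=s_{p+q-r,p+q-m}s_{p,q}$ when $[m,r]\subset[p,q]$. The kernel $PJ_n$ of $J_n\to S_n$ is the fundamental group of the real moduli space $\overline{\mathcal M}_{0,n+1}(\mathbb R)$.

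**Previous results.**

- Davis, Januszkiewicz and Scott showed that this manifold is nonpositively curved, and that $J_5$ is quasi-isometric to a right-angled Coxeter group [DJS1, DJS2].
- Mostovoy embedded $PJ_n$ in a right-angled Coxeter group [Mo]. Bellingeri, Chemin and Lebed used this to solve the word problem and to study torsion and centres. They proposed viewing $J_n$ as a deformation of a right-angled Coxeter group [BCL].
- Genevois proved that the $J_n$ are virtually compact special, acylindrically hyperbolic for $n\ge4$, and pairwise not quasi-isometric [Ge].
- Kim and Kim showed that the maximal rank of a free abelian subgroup is $\lfloor (n-1)/2\rfloor$, and that $J_n$ is not quasi-isometric to a right-angled Artin group for $n\ge4$ [KK].

To my knowledge, the automorphisms of $J_n$ and $PJ_n$, their quasi-isometries, and the groups quasi-isometric to them were unknown for every $n\ge6$. We determine all three.

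**Theorem A.** Let $n\ge6$. Every finitely generated group quasi-isometric to $J_n$ has a finite-index subgroup isomorphic to a finite-index subgroup of $J_n$.

Let $X$ be the universal cover of $\overline{\mathcal M}_{0,n+1}(\mathbb R)$, and let $\hat J$ be the group of all lifts of the action of $S_{n+1}$. Let $\mathcal T$ be the set of lifts of the divisors where three marked points collide. Each such lift is a product with a factor $\mathbb R$, so we can cut $X$ along it and slide one half in that direction. An *earthquake* does this along all members of $\mathcal T$ at once. The precise definition is in §6.

**Theorem B.** Let $n\ge6$. Every $(\lambda,\lambda)$-quasi-isometry of $X$ is within distance $D(\lambda,n)$ of a unique earthquake with bounded shears. Hence the quasi-isometry group of $J_n$ is the group of these earthquakes. The cosets of $\hat J$ in it correspond to the bounded functions $\mathcal T\to2\mathbb Z$.

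**Theorem C.** Let $n\ge6$. Then $\mathrm{Aut}(PJ_n)=\hat J$, $\mathrm{Out}(PJ_n)\cong S_{n+1}$ and $\mathrm{Out}(J_n)=1$. Every isomorphism between finite-index subgroups of $\hat J$ is conjugation by a unique earthquake. Every finite-index subgroup has virtually free abelian outer automorphism group.

So for $N\ge7$, every self-homotopy equivalence of $\overline{\mathcal M}_{0,N}(\mathbb R)$ is homotopic to a permutation of the marked points. This is a topological counterpart of the theorem of Bruno and Mella [BM].

**Theorem D.** The group $J_n$ is quasi-isometric to a Coxeter group if and only if $n\le6$. The group $J_6$ is commensurable with the right-angled reflection group of the 4-dimensional associahedron.

We do not treat the case $n=5$ of Theorems A–C.

**Method.** As for mapping class groups [BKMM, BHS2] and the Weil–Petersson metric [Bo1], we use quasiflats to turn a quasi-isometry into a graph automorphism. We then recover points from finite configurations in the graph, an idea used for curve graphs in [AL, Bo2]. Unlike in those settings, the earthquakes survive, and Theorem A requires straightening them.

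## 2. The cube complex

### Standard facts

Write $A\preceq B$ if $A$ lies in a finite neighbourhood of $B$, and $A\sim B$ if $A\preceq B\preceq A$. In a CAT(0) cube complex, $C(H)$ denotes the carrier of a hyperplane $H$. A hyperplane *crosses* a subcomplex if it is dual to one of its edges. Distinct hyperplanes *osculate* if they do not cross but their carriers meet. We use the following standard facts (see [Ha, BHS1]).

**(C1)** Disjoint convex subcomplexes are separated by a hyperplane. Finitely many pairwise intersecting convex subcomplexes have a common vertex. The distance from a vertex to their intersection is at most the sum of its distances to them.

**(C2)** Let $Y,Y'$ be convex subcomplexes. The projection $\Pi$ of $Y'$ to $Y$ is convex and is crossed by exactly the hyperplanes crossing both. It equals $Y\cap Y'$ if this is nonempty. A set is $\preceq\Pi$ if and only if it is $\preceq Y$ and $\preceq Y'$. A shortest path from $Y$ to $Y'$, called a *bridge*, starts in $\Pi$. Its hyperplanes are those separating $Y$ from $Y'$, and they cross every hyperplane crossing $\Pi$.

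**(C3)** A partition of the hyperplanes of a convex subcomplex into mutually crossing families gives a product decomposition. Convex subcomplexes of products are products.

**(C4)** Two disjoint hyperplanes are the ends of a chain whose consecutive members osculate and whose inner members separate them.

**(C5)** If $\gamma$ is a geodesic ray, $Y$ is convex and $\gamma\preceq Y$, then all but finitely many hyperplanes crossing $\gamma$ cross $Y$.

### Labels

Put $N=n+1$ and $[N]=\{1,\dots,N\}$. A *split* is a partition of $[N]$ into two *sides* of size at least 2. We name it by either side. Its *type* is the size of the smaller side. Two splits are *compatible* if a side of one is disjoint from a side of the other.

A *dihedral order* is a numbering of the edges of an $N$-gon by $[N]$, up to symmetry. Its *diagonals* are the splits whose sides are arcs. To *flip* along a diagonal is to reverse one of its arcs.

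Let $M_N$ be the cube complex whose vertices are the dihedral orders and whose cubes are spanned by flips along pairwise compatible diagonals. It is the cubulation of $\overline{\mathcal M}_{0,N}(\mathbb R)$ dual to the tiling by associahedra, and it is a nonpositively curved closed $(N-3)$-manifold [De, DJS1]. Let $X_N$ be its universal cover. Then $X_3$ is a point, $X_4$ is a line, and $X_5$ is quasi-isometric to $\mathbb H^2$. There is an exact sequence
$$1\to PJ_n\to\hat J\to S_N\to1,$$
in which $J_n$ is the preimage of $S_n$ [DJS2, HK].

**From now on $N\ge7$.** Write $X=X_N$, let $V$ be its vertex set, and let $\omega(x)$ be the dihedral order of $x\in V$. The edges at $x$ are labelled bijectively by the diagonals of $\omega(x)$. Parallel edges have the same label, so hyperplanes are labelled by splits.

For a set $\Lambda$ of splits, let $X(x,\Lambda)$ be the component of $x$ in the union of the cubes with all labels in $\Lambda$. It is locally convex, hence convex.

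**(L1)** Crossing hyperplanes have distinct compatible labels. Osculating hyperplanes have incompatible labels.

**(L2)** All labels in $C(H)$ are compatible with the label of $H$. A path that starts in $C(H)$ and uses only such labels stays in $C(H)$.

**(L3)** A partition of the labels of a convex subcomplex into mutually compatible sets gives a product decomposition.

**(L4)** Partition $\omega(x)$ into $d\ge3$ arcs. Let $\Lambda$ consist of the splits both of whose sides are unions of at least two of these arcs. Then $X(x,\Lambda)\cong X_d$.

The first two facts follow from the definitions, and (L3) follows from (C3), (C4) and (L1). For (L4), collapsing the arcs defines a covering $X(x,\Lambda)\to M_d$.

Call $\Lambda$ *linked* if $|\Lambda|\ge2$ and $\Lambda$ is connected under incompatibility. Its *atoms* are the classes of elements of $[N]$ not separated by any member of $\Lambda$. Let $\bar\Lambda$ be the set of splits both of whose sides are unions of at least two atoms. Let $\Lambda^\perp$ be the set of splits compatible with all of $\Lambda$.

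**Lemma 1.** Let $\Lambda$ be linked, with atoms $B_1,\dots,B_d$.

(a) We have $d\ge4$ and $\Lambda\subset\bar\Lambda$. A split lies in $\Lambda^\perp$ if and only if it has a side inside an atom.

(b) Suppose $\Lambda$ is the label set of a connected subgraph containing $x$. Then $X(x,\bar\Lambda)\cong X_d$, and $X(x,\Lambda^\perp)$ is quasi-isometric to a group of cohomological dimension
$$\delta(\Lambda)=\sum_j\max(|B_j|-2,0).$$

*Proof.* (a) Each member of $\Lambda$ is incompatible with another, so each of its sides contains at least two atoms. Let $S\in\Lambda^\perp$. Each member of $\Lambda$ has a side properly contained in a side of $S$. Members using different sides of $S$ would be compatible, so by connectedness all use the same side. The other side of $S$ then lies in an atom. The converse is clear.

(b) We first show that each atom $B$ is an arc of $\omega(x)$. Name each label by its side disjoint from $B$. We may assume that the subgraph is finite. Build it one edge at a time, keeping it connected, and group the sets seen so far into *blocks* by merging sets that meet.

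By induction, each block is an arc at every vertex seen so far. Indeed, a new label together with the blocks it meets forms an arc at the vertex where the new edge is attached. Every label is inside or disjoint from every block, so this property propagates along edges. At the end the only block is $B^c$.

By (L3) and (L4), $X(x,\bar\Lambda)\cong X_d$, and $X(x,\Lambda^\perp)$ is the product of the spaces $X_{|B_j|+1}\times[0,1]$ with $|B_j|\ge2$. This product is quasi-isometric to $\prod PJ_{|B_j|}$. ∎

### 3-hyperplanes

The set $\mathcal T$ consists of the hyperplanes of type 3. We regard it as a graph in which adjacency means crossing. Each $H\in\mathcal T$ has a *triple* $t(H)$, the smaller side of its label. Crossing members of $\mathcal T$ have disjoint triples. By (L2)–(L4),
$$C(H)=X_4\times Z\times[0,1],\qquad Z\cong X_{N-2}.$$
Write its vertices as $(s,z,\epsilon)$, with $s\in\mathbb Z$. We call the lines in the first direction *$H$-lines*.

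Suppose $t(H)=\{1,2,3\}$. Along an $H$-line, the order of the triple runs periodically through $123,213,231,321,312,132$, and the labels run through $12,13,23$. Conversely, a geodesic ray whose labels are 2-subsets of one triple lies in some $H$-line. Suitable lifts of the 3-cycle $(1\,2\,3)$ and of the identity give elements $\tau_H\in\hat J$ and $\sigma_H\in PJ_n$ with
$$\tau_H(s,z,\epsilon)=(s+2,z,\epsilon),\qquad\sigma_H(s,z,\epsilon)=(s+3,z,1-\epsilon).\tag{1}$$
To check this, match the dihedral orders at one vertex and then follow edges by their labels.

**Lemma 2.** Let $H\ne H'$ in $\mathcal T$.

(a) No half of an $H$-line is $\preceq$ an $H'$-line.

(b) Infinitely many members of $\mathcal T$ cross $H$ but not $H'$.

*Proof.* (a) Otherwise, by (C5), all three 2-subsets of $t(H)$ label hyperplanes crossing both lines. So $t(H)=t(H')$, and the labels of a bridge between the lines are compatible with $t(H)$. By (L2) the carriers meet. Hence $H=H'$.

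(b) If $H'$ crosses $H$, put $h=H'$. Otherwise choose $h$ osculating $H$ and either equal to $H'$ or separating $H$ from $H'$. Anything crossing $H$ and $H'$ crosses $h$.

In both cases some triple $u\subset t(H)^c$ meets both sides of the label of $h$, and $u$ is incompatible with that label. The split $u$ is a diagonal at some vertex of $Z\cong X_{N-2}$. Cutting each of its sides into two arcs gives a line in $Z$ on which $u$ occurs infinitely often. The corresponding hyperplanes cross $H$ but not $h$. ∎

## 3. Flats

We quote four theorems.

**(T1)** [BHS2, Corollary E and §1] Let $Y$ be a CAT(0) cube complex with a proper, cocompact, virtually special action. Let $\nu$ be the largest dimension of an $\ell^1$-isometrically embedded cubical orthant. Then $\mathbb R^{\nu+1}$ does not quasi-isometrically embed in $Y$, and every quasi-isometrically embedded $\mathbb R^\nu$ is $\sim$ a finite union of such $\nu$-dimensional orthants.

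This applies to $X$ by [Ge], whose Cayley complex of $J_n$ is $X\times[0,1]$.

**(T2)** [Kl] If a proper cocompact CAT(0) space contains no Euclidean $\mathbb R^{\nu+1}$, then compact subsets of its asymptotic cones have topological dimension at most $\nu$.

**(T3)** [Sa, Theorem 1.2] If a group $A$ of finite cohomological dimension quasi-isometrically embeds in a group $B$, then $\mathrm{cd}\,A\le\mathrm{cd}\,B$.

**(T4)** [Ha] In a hyperbolic, uniformly locally finite CAT(0) cube complex, a geodesic ray or line is $\sim$ its convex hull.

Put $r=\lfloor(N-2)/2\rfloor$. This is the rank found in [KK], but we need finer information.

**Lemma 3.** Let $Y_1\times\dots\times Y_k$ be a convex subcomplex through $x$ with unbounded factors. Then $k\le r$. If $k=r$, there is a convex product $\bar Y_1\times\dots\times\bar Y_r$ such that each $\bar Y_i$ has the form $X(x,\bar\Lambda_i)$, is isomorphic to $X_4$ or $X_5$, and satisfies $Y_i=(Y_i\cap\bar Y_i)\times(\text{a cube})$.

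*Proof.* By (L3), $Y_i$ has one factor for each incompatibility component of its label set. A one-element component gives an edge. So there are $m\ge k$ linked components $\Lambda_1,\dots,\Lambda_m$ in all. Let $\Lambda_j$ have $d_j\ge4$ atoms.

Let $i\ne j$. By Lemma 1(a) and connectedness, all members of $\Lambda_j$ have a side in one atom $B_{ij}$ of $\Lambda_i$. So $B_{ij}^c$ lies in an atom of $\Lambda_j$. This atom is $B_{ji}$, since otherwise $B_{ij}^c\subset B_{ji}^c$ would lie in a single atom of $\Lambda_i$. Thus $B_{ij}\cup B_{ji}=[N]$. In particular, $\bar\Lambda_i$ and $\bar\Lambda_j$ are disjoint and mutually compatible.

Let $U_j$ be the complement of the atom of $\Lambda_j$ containing $N$. Order the indices so that $|U_1|\le\dots\le|U_m|$. For $i<j$ we have $N\in B_{ij}$, since otherwise $U_j=B_{ji}^c\subset B_{ij}\subsetneq U_i$. Hence $U_i\subset B_{ji}$.

Start with the partition of $[N]$ into singletons, and at step $j$ merge all classes in $U_j$. Before step $j$, every class lies in an atom of $\Lambda_j$. So that step removes at least $d_j-2$ classes. At least two classes remain at the end, and therefore
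$$\sum_j(d_j-2)\le N-2.$$
Hence $m\le r$. If $k=r$, then $m=r$ and every $d_j\le5$. Lemma 1(b) finishes the proof. ∎

The bound is attained at every vertex. At a vertex of $X_d$ with order $1,\dots,d$, the partitions
$$\{1,\dots,2j-1\},\quad\{2j\},\quad\{2j+1\},\quad\{2j+2,\dots,d\}\tag{2}$$
for $1\le j\le\lfloor(d-2)/2\rfloor$ define lines that span a convex product. In $X$ the first of these is an $H$-line. So every vertex of $C(H)$ lies in a *standard flat* of $H$: a convex product of $r$ lines, contained in $C(H)$, whose first factor is an $H$-line.

A *ray* is a convex subcomplex quasi-isometric to $[0,\infty)$. An *orthant* is a convex product of $r$ rays, called its *axes*. A *flat* is a convex product of $r$ factors quasi-isometric to $\mathbb R$. A flat is $\sim$ a union of $2^r$ orthants.

The hull of a cubical orthant is the product of the hulls of its coordinate rays. So Lemma 3, (T1) and (T4) give $\nu=r$ and the following statement.

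**(Q)** Every quasi-isometrically embedded $\mathbb R^r$ in $X$ is $\sim$ a finite union of orthants.

A convex subcomplex of a ray is bounded or $\sim$ that ray. So the projection of a convex subcomplex to an orthant is $\sim$ a product of some of its axes. With (C2), this gives two more facts.

**(O1)** A ray that is $\preceq$ a finite union of orthants is $\sim$ an axis of one of them.

**(O2)** An orthant that is $\preceq$ a finite union of orthants is $\preceq$ one of them.

The next lemma uses a standard argument going back to [KL].

**Lemma 4.** For each $\lambda$ there is $D$ with the following property. If the image of a $(\lambda,\lambda)$-quasi-isometric embedding $\mathbb R^r\to X$ is $\preceq$ a convex subcomplex $Y$, then it lies within distance $D$ of $Y$.

*Proof.* Suppose not. Take a sequence of counterexamples, rescale by the supremal distances, and place the base points where these distances are nearly attained. In an asymptotic cone $X_\infty$, we get a bilipschitz embedding $q:\mathbb R^r\to X_\infty$ within distance 1 of a closed convex set $Y_\infty$, with $q(0)\notin Y_\infty$.

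Take a ball $B$ about $0$ such that $q(\partial B)$ is at distance more than 1 from $q(0)$. Project $q|_B$ to $Y_\infty$ and interpolate along geodesics on a collar. This gives a map $q':B\to X_\infty\setminus\{q(0)\}$ that agrees with $q$ on $\partial B$. The geodesic homotopy from $q|_B$ to $q'$ fixes $\partial B$. Its image $Q$ is compact, so $\dim Q\le r$ by (T2).

Choose a small open ball $U\ni0$ with $q(\bar U)\cap q'(B)=\emptyset$. Map $q(B)\cup q'(B)$ to $B/(B\setminus U)=S^r$ by $q^{-1}$ on $q(B)$ and by a constant on $q'(B)$. Since $\dim Q\le r$, this map extends over $Q$ [HW, Theorem VI.4]. So the degree-one collapse $B\to S^r$ is null-homotopic relative to $\partial B$, a contradiction. ∎

Call a ray *special* if it is $\sim$ a half of an $H$-line for some $H$. Call a flat *admissible* if each factor either is an $H$-line for some $H$ or contains no special ray.

**Lemma 5.** If $O$ is an orthant and $f$ is a quasi-isometry of $X$, then $f(O)$ is $\preceq$ an admissible flat.

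*Proof.* First let $f$ be the identity. By Lemma 3, the axes of $O$ are $\sim$ geodesic rays $\gamma_i\subset\bar Y_i$. We choose one factor in each $\bar Y_i$.

- If $\gamma_i$ is special, then by (C5) a tail of it lies in an $H$-line. That line lies in $\bar Y_i$, because its labels do. We choose it.
- If $\gamma_i$ is not special and $\bar Y_i\cong X_4$, we choose $\bar Y_i$. By the previous case, neither of its ends is special.
- Otherwise $\bar Y_i\cong X_5$ has uncountably many boundary points, and only countably many are special. We choose the hull of a geodesic joining the end of $\gamma_i$ to another non-special point.

The product of these factors is the required flat.

For general $f$, this case and (Q) show that $f(O)$ is $\preceq$ a finite union of admissible flats $F_j$. Let $\bar f$ be a quasi-inverse. Each $\bar f(F_j)$ is $\sim$ a finite union of orthants. By (O2), $O\preceq\bar f(F_j)$ for some $j$. ∎

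**Lemma 6.** Let $R$ be a non-special ray. There is a convex subcomplex $P$ with $R\preceq P$ such that:

- $P$ quasi-isometrically embeds in a group of cohomological dimension at most $N-5$;
- $O\preceq P$ for every orthant $O$ with $R\preceq O$.

*Proof.* Replace $R$ by the hull of a geodesic ray $\gamma\subset R$ on which every label occurs infinitely often. Let $x$ be its initial vertex and $\Lambda$ its label set. Each incompatibility component of $\Lambda$ gives an unbounded factor of $R$, so $\Lambda$ is linked. Put
$$P=R\times X(x,\Lambda^\perp)\subset X(x,\Lambda\cup\Lambda^\perp).$$
If $\Lambda$ had exactly four atoms, three of them singletons, then $R$ would be special. In all other cases $\sum_j\min(|B_j|,2)\ge6$, so $\delta(\Lambda)\le N-6$. This proves the first property.

Now let $R\preceq O$. By (O1), $O=R_1\times O'$ with $R_1\sim R$. By (C5), every label in $\Lambda$ is carried by a hyperplane crossing both $R$ and $R_1$. So the labels of $O'$, and those of a bridge from $R$ to a copy of $R_1$ in $O$, lie in $\Lambda^\perp$. Hence $P$ meets that copy of $R_1$ and contains a copy of $O'$. By (C2), $P\cap R_1\sim R_1$. Since $P\cap O$ is a product, $P\cap O\sim O$. ∎

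## 4. Quasi-isometries preserve 3-hyperplanes

Fix a $(\lambda,\lambda)$-quasi-isometry $f:V\to V$.

**Proposition 7.** The image under $f$ of a special ray is $\sim$ a special ray.

*Proof.* Let $\ell$ be an $H$-line through $x$, with $\omega(x)=(1,\dots,N)$ and $t(H)=\{1,2,3\}$. Let $\ell^+$ be a half of $\ell$.

*Step 1: $f(\ell^+)$ is $\sim$ a ray.* Let $F$ be the standard flat defined by (2). Let $F'$ be the one defined by the images of those partitions under $i\mapsto4-i \pmod N$.

The two families share only their first partition. For $j\ge3$, this is seen from the arc containing 1. For $j=2$, the elements 4 and 5 are separated in one partition and not in the other. A half of any other coordinate line of $F$ has three pairwise incompatible labels, which determine its partition. So it does not lie in $F'$, and $F\cap F'\sim\ell$.

By (Q), $f(F)\sim\bigcup O_i$ and $f(F')\sim\bigcup O'_j$. By (C2), $f(\ell)$ is $\sim$ the union of the projections of the $O'_j$ to the $O_i$. Each projection is $\sim$ a product of axes. Since $f(\ell)$ is a quasi-line, each is bounded or $\sim$ one axis. So $f(\ell^+)\sim R$ for some ray $R$.

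*Step 2: $R$ is special.* Suppose not, and take $P$ from Lemma 6. Let $\tau=\tau_H^{\pm1}$ translate towards $\ell^+$. Choose $g_k\in\hat J$ so that $f_k=g_kf\tau^k$ fixes $x$. The complexes $g_kP$ stay at bounded distance from $x$.

After passing to a subsequence, $f_k$ converges pointwise to a $(\lambda,\lambda)$-quasi-isometric embedding $f_\infty$, and $g_kP$ converges on balls to a convex subcomplex $P_\infty$. By a diagonal argument, $P_\infty$ quasi-isometrically embeds in the same group as $P$.

Let $F$ now be any standard flat of $H$. It is $\tau$-invariant, and $f(F)$ is $\sim$ a finite union of orthants $O$. If $R\preceq O$, then $O\preceq P$. Otherwise the projection of $O$ to $R$ is bounded, so $\mathrm{dist}(f\tau^ky,O)\to\infty$ for every $y$. It follows that $f_\infty(F)\preceq P_\infty$.

By Lemma 4, $f_\infty(F)$ lies in a neighbourhood of $P_\infty$ whose size does not depend on $F$. Thus $f_\infty(C(H))\preceq P_\infty$. But $C(H)$ is quasi-isometric to $\mathbb Z\times PJ_{N-3}$, which has cohomological dimension $N-4$. This contradicts (T3). ∎

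**Proposition 8.** There is $\varphi\in\mathrm{Aut}(\mathcal T)$ such that $f(C(H))$ lies within distance $D(\lambda,N)$ of $C(\varphi H)$ for every $H\in\mathcal T$.

*Proof.* By Lemma 2(a), each $\sim$-class of special rays belongs to a unique $H$, and each $H$ has two classes. By Proposition 7, applied also to a quasi-inverse, $f$ permutes these classes. For a class $\xi$ of $H$, let $\xi^\perp$ be the set of classes of the hyperplanes crossing $H$.

Let $\eta\in\xi^\perp$ belong to $K$. At a vertex of $C(H)\cap C(K)$, the $H$-line and the $K$-line span a product with the copy of $X_{N-4}$ obtained by collapsing their two triples. By (2), $\xi$ and $\eta$ are therefore axes of one orthant.

By Lemma 5 and (O1), $f\xi$ and $f\eta$ are ends of factors of one admissible flat. If the factors coincide, $f\xi$ and $f\eta$ are the two classes of one hyperplane. If the factors differ, their triples are disjoint, so the two hyperplanes cross by (L1).

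The same holds for the quasi-inverse. So $f(\xi^\perp)$ and $(f\xi)^\perp$ differ by a finite set. By Lemma 2(b), two classes $\xi,\xi'$ belong to the same hyperplane exactly when $\xi^\perp$ and $\xi'^\perp$ differ by a finite set. Hence $f$ induces a bijection $\varphi$ of $\mathcal T$. By the previous paragraph, $\varphi^{\pm1}$ preserve crossing.

Each orthant of a standard flat of $H$ maps into a finite neighbourhood of an admissible flat that has a $\varphi H$-line as a factor. By Lemma 1(a) and (L2), such a flat lies in $C(\varphi H)$. Lemma 4 gives the uniform bound. ∎

## 5. Recovering the vertices

For $x\in V$, let $\mathcal T(x)$ be the set of the $N$ members of $\mathcal T$ whose carriers contain $x$. Put $t_i=\{i-1,i,i+1\}$, with indices modulo $N$.

**Lemma 9.** Let $H_1,\dots,H_N\in\mathcal T$ have triples $t_1,\dots,t_N$. Suppose that $H_i$ crosses $H_j$ whenever $t_i\cap t_j=\emptyset$. Then their carriers have exactly one common vertex.

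*Proof.* No split is compatible with all the $t_i$, so the intersection contains no edge. By (C1), it suffices to show that no hyperplane separates two of the carriers $C_i=C(H_i)$.

**The case $N\ge8$.** The family $t_5,t_7,t_8,\dots,t_{N-1}$ is linked and has $t_2$ as an atom. So any split compatible with this family is compatible with $t_2$. By (L1) and (L2):

(∗) No hyperplane osculating $H_2$ crosses all of $C_5,C_7,C_8,\dots,C_{N-1}$.

Suppose that $h$ separates $C_2$ from $C_4$. If $H_5$ crossed $h$, then by (C4) it would cross a hyperplane that separates $C_2$ from $C_4$ and osculates $H_2$. That hyperplane also crosses $C_7,\dots,C_{N-1}$, which meet both $C_2$ and $C_4$. This contradicts (∗).

So $C_5$ lies in the half-space of $h$ containing $C_2$. By the symmetry $i\mapsto6-i$, the carrier $C_1$ lies in the other half-space. But $H_1$ crosses $H_5$. We conclude that $C_i$ meets $C_{i+2}$ for every $i$.

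Now $C_5,\dots,C_{N-1}$ all meet both $C_2$ and $C_3$. If $C_2$ and $C_3$ were disjoint, a separating hyperplane osculating $H_2$ would contradict (∗).

**The case $N=7$.** The crossing pattern is the cycle $2,5,1,4,7,3,6$. For a hyperplane $h$, put $I(h)=\{i:h\text{ crosses }C_i\}$. We need two observations.

1. *If both neighbours of an index lie in $I(h)$, so does the index.* Consider the index 6, with neighbours 2 and 3. The projection $\Pi$ of $C_3$ to $C_2$ meets $C_6$, as one sees by projecting a vertex of $C_3\cap C_6$. Its labels are compatible with $t_2$ and $t_3$, hence with their atom $t_6$. So $\Pi\subset C_6$.

2. *If $i\in I(h)$ and the label of $h$ is a 2-subset of $t_i$, then both neighbours of $i$ lie in $I(h)$.* Indeed, $h$ crosses every $H_i$-line, and each neighbouring carrier contains one.

Suppose that $h$ separates two carriers. By observation 1, the complement of $I(h)$ consists of two arcs of the cycle, each of length at least 2. Their carriers lie in opposite half-spaces of $h$. So $I(h)$ contains no three consecutive vertices of the cycle, and one of the arcs has length 2. After a rotation, this arc is $\{5,1\}$ and $2,4\in I(h)$.

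By Lemma 1(a), the label of $h$ is $\{1,2\}$, $\{4,5\}$ or $\{6,7\}$. Observation 2 excludes the first two labels, and then shows that $6,7\notin I(h)$. Observation 1 then gives $3\notin I(h)$. Thus every hyperplane separating two carriers has $I=\{j,j+2\}$ and label $(t_j\cup t_{j+2})^c$ for some $j$.

Our $h$ is disjoint from $H_6$, and their labels are compatible. By (L1) and (C4), some $h'$ osculating $h$ separates $h$ from $H_6$. Then $h'$ separates $C_5$ from $C_6$, so $2\in I(h')$. Its label is therefore $\{6,7\}$ or $\{4,5\}$. Both are compatible with the label of $h$, contradicting (L1). ∎

Call a bijection $\Phi:V\to V$ a *pattern map* if there is $\varphi\in\mathrm{Aut}(\mathcal T)$ with $\mathcal T(\Phi x)=\varphi\mathcal T(x)$ for all $x$. Each of $\Phi$ and $\varphi$ determines the other.

**Proposition 10.** The quasi-isometry $f$ is within distance $D(\lambda,N)$ of a pattern map.

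*Proof.* Take $\varphi$ from Proposition 8. Write $\mathcal T(x)=\{H_i\}$ in cyclic order, and put $u_i=t(\varphi H_i)$.

We claim that $|u_i\cap u_{i+1}|\ge2$. Suppose not. Take a bridge between $C(\varphi H_i)$ and $C(\varphi H_{i+1})$, starting at $y$, and extend it by the edges dual to these two hyperplanes. Its label set $\Lambda$ is linked, by (C4) and (L1). The atoms inside $u_i\cup u_{i+1}$ have size at most 2, and at most $N-5$ elements remain. So $\delta(\Lambda)\le N-7$.

By (C2), the projection of the second carrier to the first lies in $X(y,\Lambda^\perp)$. On the other hand, $C(H_i)\cap C(H_{i+1})$ contains a copy of $X_{N-3}$, and $f$ maps it into a finite neighbourhood of this projection. Since $\mathrm{cd}\,PJ_{N-4}=N-6$, this contradicts (T3) and proves the claim.

Now $u_i\cap u_{i+3}=\emptyset$. So exactly one element $o_i$ is dropped in passing from $u_i$ to $u_{i+1}$, and $u_i=\{o_i,o_{i+1},o_{i+2}\}$. The $o_i$ are distinct, because triples at cyclic distance at least 3 are disjoint. After renaming the elements of $[N]$, Lemma 9 gives a unique vertex $\Phi x$ with $\mathcal T(\Phi x)=\varphi\mathcal T(x)$.

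A quasi-inverse of $f$ gives the inverse of $\Phi$. Proposition 8 and (C1) bound $\mathrm{dist}(fx,\Phi x)$. ∎

## 6. Earthquakes

Let $\Phi$ be a pattern map. The non-crossing graph on $\mathcal T(x)$ is the square of an $N$-cycle. Its automorphisms are dihedral, since for $N\ge7$ the edges of the cycle are exactly the edges lying in two triangles. So there is a unique $\pi_x\in S_N$ such that
$$\pi_x\omega(x)=\omega(\Phi x)\quad\text{and}\quad\pi_xt(H)=t(\varphi H)\ \text{ for all }H\in\mathcal T(x).$$

**Lemma 11.**

(a) If $xy$ is an edge whose label $A$ has type different from 3, then $\Phi x\,\Phi y$ is an edge labelled $\pi_xA$, and $\pi_y=\pi_x$.

(b) For $H\in\mathcal T$, after suitably numbering the half-spaces of $\varphi H$, the map $C(H)\to C(\varphi H)$ has the form
$$(s,z,\epsilon)\mapsto(\alpha_\epsilon(s),\psi(z),\epsilon),$$
where $\alpha_0,\alpha_1$ are isometries of $\mathbb Z$.

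(c) If $\alpha_1-\alpha_0$ is a constant $m$, then $m$ is even. If moreover $6\mid m$, then $\pi_x=\pi_y$ for every edge $xy$ dual to $H$.

*Proof.* Let $xy$ be any edge, and let $B$ be a side of its label with $|B|\ge4$. We claim:

(†) Every hyperplane separating $\Phi x$ from $\Phi y$ has a label $\pi_xS$, where $S$ has a side inside $B^c$.

The members of $\mathcal T(x)$ with triple inside $B$ also lie in $\mathcal T(y)$. So $S$ is compatible with all these triples. If $|B|\ge5$, their atoms are $B^c$ and singletons, and (†) follows from Lemma 1(a).

For a label $A$ of type 2, this forces $S=A$. So $\Phi x\,\Phi y$ is an edge labelled $\pi_xA$, and $\omega(\Phi y)=\pi_x\omega(y)$. Then $\pi_x^{-1}\pi_y$ is a symmetry of $\omega(y)$ fixing two consecutive triples, so it is trivial. This proves (a) for type 2.

Now let $B=(b_1,b_2,b_3,b_4)$. The only possible exception to (†) is a hyperplane $h$ with $S=\{b_2,b_3\}$. Let $x',y'$ be the neighbours of $x,y$ across the label $\{b_1,b_2\}$. By the type 2 case, $\pi_{x'}=\pi_x$, and $h$ does not separate $\Phi x$ from $\Phi x'$. Nor does it separate $\Phi x'$ from $\Phi y'$, since the middle pair at $x'$ is $\{b_1,b_3\}$. So $h$ is dual to the edge $\Phi y\,\Phi y'$.

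Let $K\in\mathcal T(x)\cap\mathcal T(y)$ have triple $\{b_2,b_3,b_4\}$. By (L2), $\Phi y'\in C(\varphi K)$, so $y'\in C(K)$. This is impossible, because $\{b_1,b_2\}$ is incompatible with $t(K)$. This proves (†).

For labels of type at least 4, applying (†) to both sides gives $S=A$. Then (a) follows as before.

(b) By (a), $\Phi$ maps each $H$-line isometrically onto a $\varphi H$-line. By (a) and (†), the images of the ends of an edge in the $Z$-direction differ only in their $z$-coordinate. By (†), the images of the ends of an edge dual to $H$ have the same $z$-coordinate. They lie on different lines, since $\Phi$ is injective. This gives the stated form.

(c) Assume $t(H)=\{1,2,3\}$ and $\omega(x)=(1,\dots,N)$. After composing with an element of $\hat J$, assume also that $\pi_x=1$. Then $\pi_y$ preserves the arc $4,\dots,N$ and each consecutive triple in it, so it fixes that arc pointwise.

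The vertex $\Phi y$ is $|m|$ steps along a $\varphi H$-line from a vertex with order $\omega(y)$. So $\pi_y$ has sign $(-1)^m$. By (a), $\alpha_0$ preserves labels, while $\alpha_1=\alpha_0+m$ permutes them by $\pi_y$. Thus $\pi_y$ shifts the 3-periodic sequence of labels by $m$. It is therefore an even permutation, and it is trivial when $3\mid m$. ∎

It follows, by counting crossings modulo 2 along a path, that $H$ separates $x$ from $y$ if and only if $\varphi H$ separates $\Phi x$ from $\Phi y$.

**Definition.** An *earthquake* is a pattern map for which $\alpha_1-\alpha_0$ is constant for every $H$. The absolute value of this constant is its *shear* along $H$.

A *gluing* $c$ assigns to each $H\in\mathcal T$ a matching
$$(s,z,0)\leftrightarrow(s+c_H,z,1),\qquad c_H\in\mathbb Z.$$
It is *even* if every $c_H$ is even. The edges of $X$ give the gluing $0$. Earthquakes form a group that acts on gluings. They take matchings of $H$ to matchings of $\varphi H$ by parity-preserving isometries of $\mathbb Z$.

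**Lemma 12.** Earthquakes act transitively on even gluings, and the stabiliser of $0$ is $\hat J$.

*Proof.* An earthquake fixing $0$ preserves all edges. By Lemma 11, $\pi_x$ is independent of $x$, and the earthquake is a lift of this permutation.

Fix $o\in V$. Let $T_H$ be the identity on the half-space of $H$ containing $o$, and $\tau_H$ on the other half-space. If $K\in\mathcal T$ crosses $H$, then $K$ and the hyperplanes crossing $K$-lines all cross the factor $Z$ of $C(H)$. So $\tau_H$ preserves each of them, together with its half-spaces. Therefore $T_H$ is an earthquake with shear 2 along $H$ and shear 0 elsewhere.

Given an even gluing $c$, enumerate $\mathcal T=\{H_1,H_2,\dots\}$. Put $\Phi_0=1$. Obtain $\Phi_k$ by composing $\Phi_{k-1}$ with a power of $T_{\varphi_{k-1}H_k}$, chosen so that $\Phi_k$ takes $c_{H_k}$ to $0$.

The images of $x$ and of the members of $\mathcal T(x)$ change at step $k$ only if $H_k$ separates $o$ from $x$. So $\Phi_k$ and $\varphi_k$ converge pointwise to injections $\Phi$ and $\varphi$, with $\mathcal T(\Phi x)=\varphi\mathcal T(x)$. The map $\Phi$ takes the neighbours of $x$ in the graph reglued by $c$ onto the neighbours of $\Phi x$. So $\Phi$ is surjective, and hence so is $\varphi$. Thus $\Phi$ is an earthquake taking $c$ to $0$. ∎

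**Proof of Theorem B.** By Lemma 11, a pattern map preserves all edges except those of type 3. It sends the ends of such an edge to points at distance $1+|\alpha_1(s)-\alpha_0(s)|$. So a pattern map is a quasi-isometry if and only if it is an earthquake with bounded shears. Proposition 10 now gives existence.

Two earthquakes at bounded distance induce the same $\varphi$, by Lemma 2(a). Hence they are equal. Lemma 12 gives the description of the cosets. ∎

## 7. Rigidity and automorphisms

**Proof of Theorem A.** Let $G$ be quasi-isometric to $J_n$. Its left translations give uniform quasi-isometries of $X$. By Theorem B, these are uniformly close to a genuine action of $G$ on $V$ by earthquakes. This action has finite stabilisers, finitely many orbits and uniformly bounded shears.

*Step 1: an invariant gluing.* For each $H$, let $c_H$ be the midpoint between the extreme values of the bounded set $\{(g\cdot0)_H:g\in G\}\subset2\mathbb Z$. Then $c$ is a bounded $G$-invariant gluing. It need not be even.

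*Step 2: invariant labels.* Put $a_H=c_H$ if $c_H$ is even, and $a_H=c_H+3$ otherwise. Then $a$ is even, and $g\cdot a$ differs from $a$ by $0$ or $\pm6$ in each coordinate. Conjugate the action, and move $c$, by an earthquake taking $a$ to $0$. Now all shears are 0 or 6.

By Lemma 11, each $g\in G$ has a constant permutation $\pi_x$. This defines a homomorphism $G\to S_N$. Its kernel $G_1$ preserves the triples of 3-hyperplanes and the labels along $H$-lines.

*Step 3: invariant half-spaces.* For each triple, count modulo 2 the hyperplanes with that label that separate $o$ from $x$. Call the resulting vector $p(x)$. For $g\in G_1$ we have $p(gx)=p(x)+p(go)$. So $g\mapsto p(go)$ is a homomorphism to a finite group. Let $G_0$ be its kernel.

Suppose that $g\in G_0$ stabilises $H$. It preserves each half-space of $H$, because $H$ is the only hyperplane with its label that crosses $C(H)$. It preserves the direction of the $H$-lines, because it preserves their labels. So it acts on the matchings of $H$ by a translation. This translation fixes $c_H$, so it is trivial.

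*Step 4: conclusion.* Choose an even matching for one hyperplane in each $G_0$-orbit. By Step 3, these choices extend to a $G_0$-invariant even gluing. By Lemma 12, a further conjugation gives a homomorphism $G_0\to\hat J$ with finite kernel and finite-index image.

The image is virtually compact special [Ge], so it is residually finite and good in the sense of Serre [Sc]. An extension of a finitely generated, residually finite, good group with finite kernel is residually finite [GJZ]. So a finite-index subgroup of $G_0$ embeds with finite index in $\hat J$. Intersecting its image with $J_n$ finishes the proof. ∎

**Proof of Theorem C.** An isomorphism $\theta:\Gamma\to\Gamma'$ between finite-index subgroups of $\hat J$ induces a quasi-isometry of $X$. Let $\Phi$ be the earthquake close to it. Uniqueness in Theorem B gives $\Phi\gamma=\theta(\gamma)\Phi$ for all $\gamma\in\Gamma$. An earthquake centralising $\Gamma$ has bounded displacement, so it is trivial. Thus $\Phi$ is unique, and $\mathrm{Aut}(\Gamma)$ is the normaliser of $\Gamma$ in the earthquake group.

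This normaliser acts on the set $L$ of $\Gamma$-invariant even gluings. By (1), the element $\sigma_H\in PJ_n$ acts on the matchings of $H$ by $m\mapsto-m$. So if $\Gamma\supset PJ_n$, then $L=\{0\}$, and $\mathrm{Aut}(\Gamma)$ is the normaliser of $\Gamma$ in $\hat J$. For $PJ_n$ this is $\hat J$. For $J_n$ it is $J_n$, since $S_n$ is self-normalising in $S_{n+1}$.

In general $L\cong\mathbb Z^k$, where $k$ counts the $\Gamma$-orbits of those $H$ whose stabiliser acts trivially on matchings. The group $\mathrm{Out}(\Gamma)$ acts on $L$ by Euclidean isometries, and the stabiliser of $0$ is finite.

For $c\in L$, choose an earthquake $\Phi_c$ taking $c$ to $0$. The subgroup $\Phi_c\Gamma\Phi_c^{-1}\le\hat J$ has as many vertex orbits as $\Gamma$. So its index is bounded, and only finitely many subgroups occur. Gluings giving the same subgroup lie in the same orbit of the normaliser. Thus $\mathrm{Out}(\Gamma)$ acts properly on $L$ with finitely many orbits, so it is virtually $\mathbb Z^k$. ∎

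## 8. Coxeter groups

Any gluing $c$, even or not, defines a new cubulation $X^c$ of the manifold $X$. In each strip $X_4\times[0,1]$, replace the squares by the parallelograms prescribed by $c_H$. The carriers of pairwise crossing members of $\mathcal T$ intersect in the product of their strips with one further factor, so these replacements are compatible.

The vertices, their links and the edges of type different from 3 are unchanged. So $X^c$ is a CAT(0) cube complex, and its hyperplanes still have types. Earthquakes fixing $c$ are automorphisms of $X^c$. If $c$ is bounded, then $X^c$ is quasi-isometric to $X$.

**Proof of Theorem D.** The groups $J_2$ and $J_3$ are Coxeter groups, $J_4$ is quasi-isometric to $\mathbb H^2$, and $J_5$ is covered by [DJS2].

**The case $n=6$.** Take every $c_H=1$. Every edge $xy$ of $X^c$ has type 2 or 3. Identify the heptagons $\omega(x)$ and $\omega(y)$ by the isomorphism that is the identity on the larger arc.

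This identification takes each edge at $x$ spanning a square with $xy$ to the parallel edge at $y$. The only case to check is an edge along an $H$-line, when $xy$ is dual to $H$. The two positions of a pair inside the triple are exchanged by the flip, and again by each step along the line. Since $c_H$ is odd, the position is preserved.

The holonomy around a square fixes every diagonal of some triangulation, so it is trivial. As $X^c$ is simply connected, its edges can be coloured by the 14 diagonals of one heptagon, compatibly with links and parallelism. So $X^c$ is the Davis complex of the right-angled Coxeter group generated by these diagonals, with compatible diagonals commuting. By Theorem A, this group is commensurable with $J_6$.

**The case $n\ge7$.** Suppose that a Coxeter group $W$ is quasi-isometric to $J_n$. By Step 1 in the proof of Theorem A, $W$ acts properly and cocompactly on some $X^c$. This is a contractible manifold of dimension $d=N-3\ge5$.

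Let $s$ be a Coxeter generator acting nontrivially, and let $F$ be its convex fixed set. Every path from $w$ to $sw$ in the Cayley graph of $W$ contains an edge flipped by $s$. So there is $D$ such that every path in $X^c$ from a point to its image under $s$ meets the closed $D$-neighbourhood $F_D$ of $F$.

Thus $X^c\setminus F_D$ is empty or disconnected. By Alexander duality, $H_c^d(F_D)$ or $H_c^{d-1}(F_D)$ is nonzero. Since $F_D$ properly deformation retracts to $F$, we get $\dim F\ge d-1$. An automorphism fixing a top-dimensional cube pointwise is trivial, so $\dim F=d-1$.

We claim that any involution in the image of $W$ with a $(d-1)$-dimensional fixed set is a reflection in a hyperplane of type 2 or 3. Consider a cube whose interior meets the fixed set in dimension $d-1$.

Suppose first that the involution fixes a vertex $x$ of this cube. Then $\pi_x$ is a nontrivial symmetry of $\omega(x)$. Either it fixes $N-4$ pairwise compatible diagonals, or it preserves a triangulation and fixes $N-5$ of its diagonals. But a nontrivial symmetry cannot fix two diagonals with a common endpoint. So it fixes at most $(N-2)/2<N-4$ pairwise compatible diagonals. It also fixes at most one diagonal of an invariant triangulation, since otherwise it would fix the path between two of them in the dual tree. Both options are impossible.

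So the involution is a reflection in a midcube. It flips an edge $xy$ and fixes the dual hyperplane pointwise. If the label of $xy$ had type at least 4, then $\pi_x$ would fix every consecutive triple in each side, and hence would be the identity. This would give $\omega(x)=\omega(y)$, which is false. The claim follows.

A discrete group generated by reflections of a connected manifold acts simply transitively on the chambers cut out by its mirrors [Da, §4]. Since $W$ has finitely many vertex orbits, each chamber contains only finitely many vertices. But (L4), applied to arcs of sizes $2,2,2,N-6$, gives a bi-infinite line whose edges all have type 4. This line crosses no mirror, so it lies in one chamber. This contradiction completes the proof. ∎
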